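\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\SL}{\operatorname{SL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\title[Lebesgue Spectrum on Branched Covers of Tori]{Lebesgue Spectrum for Geodesic Flows\\ on Branched Covers of Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The geodesic flow of every translation surface which covers a flat torus has countable Lebesgue spectrum on the orthogonal complement of the functions of the direction. No condition is imposed on the degree, on the monodromy or on the position of the branch points. The same holds for all almost integrable polygonal billiards and for the surface of the cube. The proof combines renormalization on Farey arcs with the Kakeya maximal inequality in the plane.
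\end{abstract}
\maketitle

\section{Introduction}

Two geodesic flows are attached to a translation surface: the Teichm\"uller flow, which deforms it, and the flow of its own flat metric. For both, it is an old question whether push-forwards of circles converge. For the Teichm\"uller flow, G.~Forni \cite{Fo1} derived convergence outside a set of times of zero density from the theorems of Eskin, Mirzakhani and Mohammadi, and conjectured that no times need to be removed. A solution has recently been announced by O.~Solan \cite{So}. For the flat geodesic flow the question goes back to M.~Boshernitzan. J.~Chaika and P.~Hubert \cite{CH} proved a theorem of the same shape as Forni's: on almost every surface in every $\SL(2,\R)$-orbit, large circles equidistribute outside a set of radii of zero density.

For square-integrable data, such exceptional sets reflect the spectral type of the flow. Convergence outside a set of zero density means that spectral measures have no atoms. Convergence along all times, called \emph{Keplerian shear} by D.~Thomine \cite{Th}, means that their Fourier transforms vanish at infinity. Lebesgue spectrum is the strongest property of this kind. It cannot come from individual directions, since linear flows are never mixing \cite{Ka}. Nor is it accessible by stretching smooth curves, as for the torus or for the flows of \cite{FFK}: in higher genus, a circle of radius $t$ is cut by the cone points into about $t^2$ arcs, of average length about $1/t$.

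In this note we determine the spectral type of the geodesic flow for all branched covers of tori. This class contains the square-tiled surfaces and is dense in every stratum. We have not found in the literature any surface of higher genus for which the spectral type had been determined.

\smallskip
Let $S$ be a compact connected translation surface, and let $\phi^\theta_t$ denote its linear flow in the direction $\theta\in\T$. The geodesic flow is
$$
\Phi_t(p,\theta)=(\phi^\theta_t(p),\theta),\qquad (p,\theta)\in S\times\T .
$$
We call $S$ a \emph{torus cover} if there is a branched covering $\pi$ from $S$ to a flat torus which is a translation in local charts. Our main result is the following.

\begin{theorem}\label{thm:main}
For every torus cover $S$, the geodesic flow has countable Lebesgue spectrum on the orthogonal complement in $L^2(S\times\T)$ of the functions of $\theta$.
\end{theorem}

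On a torus this holds because the unit circle is curved. The rest of the spectrum is absolutely continuous for a different reason, in which curvature plays no part. Let $S_0$ be the largest unbranched cover of the torus through which $\pi$ factors.

\begin{theorem}\label{thm:speed}
Let $S$ be a torus cover and let $s:\T\to(0,\infty)$ be Lipschitz. The flow $(p,\theta)\mapsto(\phi^\theta_{s(\theta)t}(p),\theta)$ has absolutely continuous spectrum on the orthogonal complement of $L^2(S_0\times\T)$.
\end{theorem}

Theorem~\ref{thm:main} has the following consequences.

\begin{corollary}\label{cor:push}
Let $S$ be a torus cover of unit area.
\begin{enumerate}
\item Let $\mathcal N\subset\R$ be any Borel set of zero Lebesgue measure. For almost every $\theta$, all spectral measures of $\phi^\theta$ on functions of zero average vanish on $\mathcal N$.
\item For every absolutely continuous probability measure $\nu$ on $S\times\T$, the push-forwards $(\Phi_t)_*\nu$ converge as $t\to\infty$, with no exceptional times, to the product of the area and of the marginal of $\nu$ on $\T$.
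\end{enumerate}
\end{corollary}

A polygon is \emph{almost integrable} \cite{Gu} if the reflections in its sides generate a discrete group. Slits are allowed, and may have arbitrary lengths. Thus the class contains all polygons drawn on the square or the triangular grid, as well as the rectangles with barriers of \cite{EMS}.

\begin{corollary}\label{cor:bill}
The billiard flow in every almost integrable polygon has countable Lebesgue spectrum on the orthogonal complement of the invariant functions. So does the geodesic flow on the surface of the cube, of the regular octahedron and of the regular icosahedron.
\end{corollary}

We outline the argument. The spectral measure to be studied is an average over directions of spectral measures of linear flows. We smooth it at resolution $1/T$ and prove that the changes from $T$ to $2T$ are summable in $L^1$. To this end we split the directions into Farey arcs of order $L=T/K$, and renormalize each arc by a matrix $A\in\SL(2,\Z)$. The contribution of an arc is then governed by the integrals of certain trigonometric polynomials on $\T^2$ along unit segments. These polynomials are small in $L^2(\T^2)$, because the cover is branched. We know nothing about the \emph{position} of the segments that matter. Their \emph{direction}, however, is that of the second row of $A$, and it equidistributes as the arc varies. This is exactly the situation handled by the Kakeya maximal inequality.

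The polynomials depend on the renormalized branch points, so we also need the direction of the row to be nearly independent of them. For Liouville branch points this fails at infinitely many scales. We let $K$ depend on $T$, and show that only $O(\log K)$ dyadic scales are unsuitable for a given $K$.

On a general surface $\T^2$ would be replaced by a dense plane in a torus of higher dimension, and our argument gives no control in the transverse directions. We are therefore unable to prove the following statement.

\begin{conjecture}
Theorem~\ref{thm:main} holds for every translation surface.
\end{conjecture}

We also prove nothing about circles centered at a single prescribed point.

\smallskip
In \S\ref{sec:av} we derive the above results from an estimate on Fej\'er means, Theorem~\ref{thm:incr}. The next three sections contain its ingredients: a bound on twisted ergodic sums (\S\ref{sec:tw}), the estimate along segments (\S\ref{sec:seg}) and the independence statement (\S\ref{sec:ind}). Each of them adapts a known technique, which is credited where it is used. They are combined in \S\ref{sec:ren}.

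\section{Averages of spectral measures over directions}\label{sec:av}

In this section we reduce our results to Theorem~\ref{thm:incr}. We write $e(t)=e^{2\pi it}$, and $\|\cdot\|_\Z$ for the distance to the nearest integer point in the maximum norm.

A \emph{marked set} is a set $Z=\bigcup_{j=0}^d(z^j+\Z^2)\subset\R^2$, where $z^0=0$ and the cosets are distinct. It is \emph{$\epsilon$-separated} if its points are at least $\epsilon$ apart in the maximum norm. Fix a finite irreducible group $G$ of unitary matrices. A flat Hermitian bundle $E$ over $(\R^2\setminus Z)/\Z^2$ is \emph{admissible} if its monodromy group is $G$, up to conjugacy, and its monodromy around some marked point is non-trivial. The fundamental group is free of rank $d+2$, so each $Z$ carries at most $|G|^{d+2}$ admissible bundles up to isomorphism.

For $x\in[0,1)$, $u\in[0,1]$ and $n\in\Z$ let
$$
\lambda_{x,u}=\{(x+uy,y):y\in\R\},\qquad k_n=k_n(x,u)=(\lfloor x+nu\rfloor,n)\in\Z^2 .
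$$
For $\chi\in\T^2=\R^2/\Z^2$ we define a unitary operator $W_{u,\chi}$ on the $L^2$ sections of $E$ over the horizontal circle $\{y=0\}$ by
$$
(W_{u,\chi}^n\Psi)(x)=e(-\chi\cdot k_n)\,\Psi(x+nu),
$$
where the vector $\Psi(x+nu)$ is carried from $(x+nu,n)$ to $(x,0)$ by parallel transport along $\lambda_{x,u}$. Note that $e(-\tau)W_{u,\chi}=W_{u,\chi+(0,\tau)}$.

Let $f$ be a section over the horizontal circle, with $|f|\le1$, which is parallel on each arc of the complement of $Z$. The Fej\'er means of its spectral measure $\sigma_\alpha$ for $W_{\alpha,0}$ are
$$
\rho_{\alpha,T}(\tau)=\frac1T\Big\|\sum_{0\le m<T}e(-m\tau)W_{\alpha,0}^mf\Big\|^2,\qquad\tau\in\R/\Z .
$$
They are trigonometric polynomials of degree less than $T$ and of integral at most $1$.

\begin{theorem}\label{thm:incr}
Let $E$ be admissible. For every $T\in\{1,2,4,\dots\}$ there is a partition $\mathcal I_T$ of $[0,1]$ into intervals of length at most $T^{-3/2}$, such that the numbers
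$$
\epsilon_T=\sum_{I\in\mathcal I_T}\Big\|\int_I(\rho_{\alpha,2T}-\rho_{\alpha,T})\,d\alpha\Big\|_{L^1(\R/\Z)}
$$
satisfy $\sum_T\epsilon_T<\infty$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:speed}]
We may assume that $\pi$ is branched and, after an affine change of coordinates, that the torus is $\R^2/\Z^2$ and that the branch locus is a marked set $Z$. Functions on $S$ are sections of the flat bundle whose fibers are the spaces of functions on the fibers of $\pi$. Split this bundle into irreducible summands. The summands with trivial monodromy around all marked points give $L^2(S_0)$. Every other summand $E$ is admissible for some $G$, and we treat one of them at a time.

By integer shears and the map $-\mathrm{Id}$, it is enough to consider the directions $(\alpha,1)$ with $\alpha\in[0,1]$. The velocity of the flow is then $(\alpha,1)/v(\alpha)$, with $v$ positive and Lipschitz. We may use the measure $d\alpha$, which is equivalent to $d\theta$. Consider the sections given in the direction $\alpha$ by
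$$
F(x+\alpha y,y)=e(jx)f(x)\,\psi(y)\,a(\alpha),\qquad 0\le x,y<1,
$$
where $j\in\Z$, the functions $\psi$ and $a$ are bounded, and $f$ is as above, transported along $\lambda_{x,\alpha}$. They span a dense subspace. Since the absolutely continuous subspace is closed and linear, it suffices to show that it contains each $F$.

Extend $\sigma_\alpha$ periodically to $\R$. For the flow of velocity $(\alpha,1)$ the spectral measure of $F$ is $|a(\alpha)|^2|\hat\psi(\tau)|^2\,d\sigma_\alpha(\tau-j\alpha)$. Hence the spectral measure of $F$ for the full flow is at most a constant multiple of the vague limit, as $T\to\infty$, of the measures with densities
$$
\nu_T(\omega)=\int_0^1v(\alpha)\,\rho_{\alpha,T}\big(v(\alpha)\omega-j\alpha\big)\,d\alpha .
$$
Let $\omega$ range over a bounded interval. On each $I\in\mathcal I_T$ replace $v(\alpha)$ and $j\alpha$ by their values at one point of $I$. By Bernstein's inequality $\|\rho'_{\alpha,T}\|_{L^1}\ll T$, this changes $\nu_T$ and $\nu_{2T}$ by $O(T^{-1/2})$ in $L^1$. Therefore
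$$
\|\nu_{2T}-\nu_T\|_{L^1}\ll\epsilon_T+T^{-1/2}
$$
on that interval. Thus $\nu_T$ converges in $L^1_{\rm loc}$, and the limit measure is absolutely continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and of its corollaries]
The space $L^2(S_0\times\T)$ is the sum of the spaces $H_\xi=e(\xi\cdot p)L^2(\T)$, where $\xi$ ranges over the dual lattice of $S_0$. On $H_\xi$ the flow is multiplication by $e(t\,\xi\cdot e_\theta)$, with $e_\theta$ the unit vector of direction $\theta$. For $\xi\ne0$ its spectral type is Lebesgue measure on $[-|\xi|,|\xi|]$. These spaces therefore add up to countable Lebesgue spectrum. By Theorem~\ref{thm:speed} the remaining spectrum is absolutely continuous, so it changes neither the type nor the multiplicity.

The spectral measure of a function on $S$ for $\Phi$ is the average of its spectral measures for the flows $\phi^\theta$. Applied to a countable dense set of functions, this gives the first part of Corollary~\ref{cor:push}. The second part follows from the Riemann--Lebesgue lemma.

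Each flow in Corollary~\ref{cor:bill} is the quotient of the geodesic flow of a torus cover, its unfolding, by a finite group of isometries with distinct derivatives. Absolute continuity passes to the quotient. The group permutes the spaces $H_\xi$ and has infinitely many free orbits. Each free orbit contributes a copy of $H_\xi$ to the quotient, hence the spectrum is again countable Lebesgue.
\end{proof}

\section{Twisted ergodic sums in most directions}\label{sec:tw}

In this section and in the next, implied constants depend only on $d$ and $G$. Given a marked set $Z$ and a slope $u$, let
$$
D_\ell=\{z_1-uz_2:\ (z_1,z_2)\in Z,\ |z_2|\le2\ell\}\subset\R/\Z .
$$
The \emph{gaps} of $D_\ell$ are the components of its complement.

\begin{lemma}\label{lem:tw}
There exists $c_1\in(0,1)$ with the following property. Let $R\ge1$ and $N\ge R^{1/c_1}$, and let $Z$ be $1/(2R)$-separated. For all $u\in[0,1]$ outside a set of measure $O(N^{-c_1})$, we have
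$$
\Big\|\sum_{0\le n<N}W^n_{u,\chi}\Psi\Big\|_{L^\infty}\ll N^{1-c_1}
$$
for every admissible $E$, every $\chi\in\T^2$, and every section $\Psi$ with $|\Psi|\le1$ which is parallel on the gaps of $D_{2R}$.
\end{lemma}

The first half of the proof is a large deviation argument with a height function, in the manner of Eskin--Masur \cite{EMa} and Athreya \cite{At}. The second half is a quantitative form of Veech's criterion \cite{Ve}, in the manner of Bufetov--Solomyak \cite{BS} and Forni \cite{Fo2}. Because of the branching, there are no exceptional twists $\chi$.

\begin{proof}
\emph{Good scales.} Let $b$ be a large integer. For $w\in\R^2$ put
$$
|w|_{j,u}=\max\big(b^j|w_1-uw_2|,\ b^{-j}|w_2|\big),\qquad |w|_j=|w|_{j,u_j},
$$
where $u_j=b^{-2j}\lfloor b^{2j}u\rfloor$. These two norms differ by a factor of at most $2$, and $|w|_j$, $|w|_{j+1}$ differ by a factor of at most $2b$. Let $u$ be uniformly distributed, and let $\mathbb E_j$ denote the expectation given $u_j$. Since $\int_0^1|X-tY|^{-1/2}dt\ll\max(|X|,|Y|)^{-1/2}$, we can fix $b$ so that
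$$
\mathbb E_j|w|_{j+1}^{-1/2}\le\tfrac18|w|_j^{-1/2}\qquad(w\neq0).
$$

For each coset $\Lambda$ of $\Z^2$ in $Z-Z$, let $m_j(\Lambda)$ be the maximum of $|w|_j^{-1/2}$ on $\Lambda\setminus\{0\}$, attained at $w^0$. A vector $w$ which attains $m_{j+1}(\Lambda)$ satisfies $|w|_j\le4b^2|w^0|_j$. If $\Lambda=\Z^2$ and some vector with this bound is independent of $w^0$, then $m_j(\Lambda)\ll1$, because their determinant is a non-zero integer. If $\Lambda\ne\Z^2$ and some vector with this bound differs from $w^0$, then $m_j(\Lambda)\ll m_j(\Z^2)$, because their difference lies in $\Z^2$. Hence
$$
\mathbb E_jm_{j+1}(\Z^2)\le\tfrac18m_j(\Z^2)+C,\qquad
\mathbb E_jm_{j+1}(\Lambda)\le\tfrac18m_j(\Lambda)+Cm_j(\Z^2).
$$
The function $Y_j=\sum_{\Lambda\ne\Z^2}m_j(\Lambda)+8C(d+1)^2m_j(\Z^2)$ therefore satisfies
$$
\mathbb E_jY_{j+1}\le Y_j/4+C',\qquad Y_0\ll R^{1/2}.
$$
Let $M=100C'$. Then $\mathbb E_j(Y_{j+1}+M)$ is always at most $1.01(Y_j+M)$, and it is at most $(Y_j+M)/2$ if $Y_j\ge3M$. It follows that
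$$
(Y_n+M)\,1.01^{-n}\,2^{\#\{j<n\,:\,Y_j\ge3M\}}
$$
is a supermartingale. As $2^{1/20}>1.01$, outside a set of measure $O(R^{1/2}e^{-cn})$ at most $n/20$ indices $j<n$ have $Y_j\ge3M$.

Fix an integer $s\ge1$ such that $Y_j<3M$ implies $|w|_{j,u}>4b^{-s}$ for all non-zero $w\in Z-Z$, and let $B=b^{2s}$. Call an integer $\ell$ \emph{good} if there is no non-zero $w\in Z-Z$ with
$$
|w_2|\le4\ell,\qquad|w_1-uw_2|\le1/(B\ell).
$$
If $j\ge s$ and $Y_j<3M$, then $b^{j-s}$ is good. So, outside the above set, all but $n/20+s$ of the scales $b^j$ with $0\le j<n$ are good.

At a good scale $\ell$ the gaps of $D_\ell$ are longer than $1/(B\ell)$. Moreover, any $B\ell$ consecutive points of an orbit of the rotation by $u$ meet every open arc of length $1/\ell$. Indeed, Dirichlet's theorem gives coprime $p,q$ with $1\le q\le B\ell$ and $|qu-p|\le1/(B\ell)$. Goodness forces $q>4\ell$, and $q$ consecutive points lie within $1/(B\ell)$ of $q$ equally spaced points.

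\smallskip
\emph{Contraction.} We discard the countably many $u$ for which a non-zero vector of $Z-Z$ is parallel to $(u,1)$. Write $W=W_{u,\chi}$ and $\Sigma_m=\sum_{n<m}W^n\Psi$, and let
$$
\beta(\ell)=\sup_{m\ge\ell}\ \sup_x|\Sigma_m(x)|/m\le1,
$$
where $x$ ranges over the points whose line $\lambda_{x,u}$ misses $Z$. Put $\ell_i=B^i\ell$. We claim that there is $\delta=\delta(d,G)>0$ such that
\begin{equation}\label{eq:contr}
\beta(\ell_5)\le(1-\delta)\beta(\ell)\quad\text{if $\ell\ge4R$ and $\ell_0,\ell_1,\ell_2,\ell_3$ are good.}
\end{equation}

Choose a gap $I$ of $D_\ell$ of length at most $1/\ell$. The section $\Sigma_\ell/\ell$ is parallel on $I$. We identify the fibers over $I$ and call its value $\zeta$. A \emph{return segment} is a segment of a line $\lambda_{x,u}$ missing $Z$, which starts at $x\in I$ and ends at a positive integer height $n$ with $x+nu\in I$ modulo $1$. For such a segment $\gamma$, let $P(\gamma)$ be the backward parallel transport along it, and let $\varpi(\gamma)=e(-\chi\cdot k_n)P(\gamma)$. Both are multiplicative under concatenation.

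Goodness has the following consequences. As $|I|>1/\ell_1$, any $\ell_2$ consecutive points of an orbit meet $I$. Hence the first return time, and the value of $\varpi$ on the first return segment, are constant on each gap of $D_{\ell_2}$ in $I$. These gaps are longer than $1/\ell_3$, so any $\ell_4$ consecutive points meet all of them. Finally, any $3\ell_2$ consecutive points are $1/\ell_3$-separated, so at most $B^3+1$ of them lie in $I$.

Suppose that \eqref{eq:contr} fails, and write $\beta=\beta(\ell)$. By splitting a long sum we find $x$ and $m\in[\ell_5,2\ell_5)$ such that $\xi=\Sigma_m(x)/m$ has norm greater than $(1-\delta)\beta$. For $\ell\le n\le m-2\ell$, the vector $\xi$ is a convex combination of the averages over $[0,n)$, $[n,n+\ell)$ and $[n+\ell,m)$, all of norm at most $\beta$. The middle one, $\xi_n=\ell^{-1}W^n\Sigma_\ell(x)$, therefore satisfies
$$
\frac\ell m|\xi_n-\xi|^2\le\beta^2-|\xi|^2\le2\delta\beta^2 .
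$$
Compare $\xi_n$ and $\xi_{n'}$ at consecutive visits $n<n'$ to $I$. The range of $n$ is longer than $\ell_4+\ell_2$, so every gap of $D_{\ell_2}$ in $I$ occurs. For small $\delta$ we obtain $\zeta\ne0$ and
\begin{equation}\label{eq:almost}
|\varpi(\gamma)\zeta-\zeta|\ll\delta^{1/2}|\zeta|\quad\text{for every first return segment }\gamma .
\end{equation}

Assume first that $E$ has rank at least two. Every leaf of the linear foliation of the punctured torus contains a half-line, hence meets $I$. Any loop can thus be cut into short arcs, each of which slides along the leaves into $I$. This shows that the first return segments, closed up inside $I$, generate the fundamental group. Every element of $G$ is then a product of at most $|G|$ of the corresponding $P(\gamma)$. By \eqref{eq:almost}, it moves the line $\mathbb C\zeta$ by $O(\delta^{1/2})$. For small $\delta$ this contradicts the irreducibility of $G$.

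Assume now that $E$ has rank one, and let $z\in Z$ have non-trivial monodromy. Follow the line through $z$ in both directions until it meets $I$ on the torus, and push the resulting segment slightly to the left and to the right. We get two return segments $\gamma_\pm$ with the same $k_n$, each made of at most $B^3+1$ first returns. By \eqref{eq:almost}, $\varpi(\gamma_\pm)=1+O(\delta^{1/2})$. But their quotient is the monodromy around $z$, a non-trivial root of unity of order at most $|G|$. For small $\delta$ this is again a contradiction, and \eqref{eq:contr} is proved.

\smallskip
Let $n=\lfloor\log_bN\rfloor$. If $c_1$ is small and $N$ is large, then outside the exceptional set there are at least $n/2$ indices $j\le n-10s$ such that \eqref{eq:contr} applies to $\ell=b^j$. Among them we can select $n/(20s)$ which are at least $10s$ apart. Hence $\beta(N)\le(1-\delta)^{n/(20s)}$, and the lemma follows after decreasing $c_1$.
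\end{proof}

\section{Averages of twisted correlations along segments}\label{sec:seg}

In this section we introduce the trigonometric polynomials mentioned in the introduction and estimate them. We shall use the large sieve inequality in the following form. If $Q$ is a trigonometric polynomial of degree at most $M$, and the circle is cut into $M$ equal arcs $\Delta$, then
\begin{equation}\label{eq:sieve}
\sum_\Delta\sup_\Delta|Q|^2\ll M\int_0^1|Q|^2 .
\end{equation}

Let $Z$, $R$ and $N$ be as in Lemma~\ref{lem:tw}, and let $E$ be admissible. The lines $x=z_1-uz_2$, with $z\in Z$ and $|z_2|\le4R$, cut the square $\{0<x,u<1\}$ into $O(R^4)$ convex \emph{cells}. Pull back $E$ by the map $(x,u)\mapsto(x,0)$, choose a parallel orthonormal frame on each cell, and extend its members by zero. This gives $O(R^4)$ sections $\Psi_i(x,u)$, and for fixed $u$ each of them is parallel on the gaps of $D_{2R}$. Let
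$$
\eta_N(n)=\Big(1-\frac{|n|}{2N}\Big)_+-\Big(1-\frac{|n|}{N}\Big)_+,\qquad\text{so that}\quad0\le\eta_N(n)\le\frac{|n|}{2N}.
$$
For an interval $J\subset[0,1]$ define
\begin{equation}\label{eq:P}
P_{ij}(\chi)=\sum_{|n|<2N}\eta_N(n)\int_J\big\langle W^n_{u,\chi}\Psi_i(\cdot,u),\Psi_j(\cdot,u)\big\rangle\,du .
\end{equation}
This is a trigonometric polynomial on $\T^2$ of degree $O(N)$.

\begin{lemma}\label{lem:L2}
We have $\|P_{ij}\|^2_{L^2(\T^2)}\ll N^{-c_1}$.
\end{lemma}

\begin{proof}
Write $\langle W^n_{u,\chi}\Psi_i,\Psi_j\rangle=\sum_{k\in\Z}\gamma_{n,k}(u)\,e(-\chi\cdot(k,n))$. The coefficient $\gamma_{n,k}(u)$ vanishes unless $|nu-k|<1$, which confines $u$ to an interval of length $2/|n|$. We have $\eta_N(0)=0$, and $2\eta_N(n)^2/|n|\le1/N$ otherwise. Parseval's identity and the Cauchy--Schwarz inequality give
$$
\|P_{ij}\|^2_{L^2}=\sum_{n,k}\eta_N(n)^2\Big|\int_J\gamma_{n,k}\Big|^2
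\le\int_0^1\!\int_{\T^2}\frac1N\sum_{|n|<2N}|\langle W^n_{u,\chi}\Psi_i,\Psi_j\rangle|^2\,d\chi\,du .
$$
The integrand is bounded, so the exceptional slopes of Lemma~\ref{lem:tw} contribute $O(N^{-c_1})$. For any other $u$, let $\sigma$ be the spectral measure of $\Psi_i$ for $W_{u,\chi}$. That lemma, applied to the twists $\chi+(0,\tau)$, shows that $\sigma(\Delta)\ll N^{-2c_1}$ for every arc $\Delta$ of length $1/(2N)$. By duality and \eqref{eq:sieve},
$$
\sum_{|n|<2N}|\langle W^n_{u,\chi}\Psi_i,\Psi_j\rangle|^2\le\sup_{\sum|a_n|^2=1}\int\Big|\sum_{|n|<2N}a_ne(n\tau)\Big|^2d\sigma(\tau)\ll N^{1-2c_1}.\qedhere
$$
\end{proof}

The next lemma is a form of C\'ordoba's Kakeya maximal inequality \cite{Co}. We give the Fourier-analytic proof, which follows Bourgain \cite{Bo}, because we need the smooth majorant that it provides.

\begin{lemma}\label{lem:Kak}
Let $P$ be a trigonometric polynomial on $\T^2$ of degree at most $M$, with $M\ge2$. There is a smooth function $g$ on the circle of directions such that
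$$
\sup_{\chi\in\T^2}\int_0^2|P(\chi+te_\vartheta)|\,dt\le g(\vartheta)\quad\text{for all }\vartheta,
$$
and such that $\int g\ll(\log M)^{1/2}\|P\|_{L^2}$ and $\|g\|_{C^7}\ll M^8\|P\|_{L^2}$.
\end{lemma}

\begin{proof}
The polynomial $P$ is reproduced by a de la Vall\'ee Poussin kernel, which is a linear combination of Fej\'er kernels. Hence $|P|\le Q:=|P|*F$, where $F\ge0$ is a trigonometric polynomial of degree $O(M)$ and of bounded integral. In particular $\|Q\|_{L^2}\ll\|P\|_{L^2}$.

Fix an even function $\varphi\ge0$ on $\R$, with $\varphi\ge1$ on $[0,2]$, whose Fourier transform is non-negative, smooth and compactly supported. For every $\chi$,
$$
\int Q(\chi+te_\vartheta)\varphi(t)\,dt\le g(\vartheta):=\sum_{k\in\Z^2}|\hat Q(k)|\,\hat\varphi(k\cdot e_\vartheta).
$$
Now $\int g\ll\sum_k|\hat Q(k)|/(1+|k|)$ and $\|g\|_{C^7}\ll M^7\sum_k|\hat Q(k)|$. Since only $|k|\ll M$ occur, both bounds follow from the Cauchy--Schwarz inequality.
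\end{proof}

\section{Independence of directions and branch points}\label{sec:ind}

In this section we estimate exponential sums over $\SL(2,\Z)$. Sums of this type underlie the effective equidistribution theorems of Str\"ombergsson \cite{St} and Str\"ombergsson--Vishe \cite{SV}. To our recollection, the idea of treating general frequencies by the delta symbol is due to S\"odergren, Str\"ombergsson and Vishe. We identify $2\times2$ matrices with vectors in $\R^4$.

\begin{lemma}\label{lem:exp}
Let $w$ be a smooth function supported in a fixed compact subset of $\R^4\setminus\{0\}$, such that $\int w(X)\varphi(\det X)\,dX=0$ for every continuous $\varphi$. Let $2\le H\le L$ and $\Theta\in\R^4$. Assume that for every integer $1\le q\le H$, either $\|q\Theta\|_\Z\le1/(HL)$ or $\|q\Theta\|_\Z\ge H^2/L$. Then
$$
\Big|\sum_{A\in\SL(2,\Z)}w(A/L)\,e(\Theta\cdot A)\Big|\ll\|w\|_{C^7}L^2H^{-1/4}.
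$$
\end{lemma}

\begin{proof}
Let $\|w\|_{C^7}=1$. We use the delta symbol of Duke, Friedlander and Iwaniec \cite{DFI} in the form given by Heath-Brown \cite[Theorem 1 and Lemma 5]{HB}. For integers $n$,
$$
\mathbf 1_{n=0}=\frac{c_L}{L^2}\sum_{q\ge1}\ \sum_{a\in(\Z/q\Z)^\times}e(an/q)\,h(q/L,n/L^2),\qquad c_L\ll1 .
$$
Here $h(x,y)$ is smooth, vanishes unless $x\le\max(1,2|y|)$, and satisfies
$$
|\partial_y^kh(x,y)|\ll_k x^{-1-k}\big(x^2+\min(1,x^2/y^2)\big).
$$
We take $n=\det A-1$ and apply Poisson summation modulo $q$. Our sum becomes
$$
c_LL^2\sum_{q\ll L}q^{-4}\sum_{V\in\Z^4}S_q(V)\,I_q\big(L(\Theta-V/q)\big),
$$
where
\begin{align*}
S_q(V)&=\sum_{a\in(\Z/q\Z)^\times}\ \sum_{B\bmod q}e\Big(\frac{a(\det B-1)+V\cdot B}q\Big),\\
I_q(\xi)&=\int w(X)\,h(q/L,\det X-L^{-2})\,e(\xi\cdot X)\,dX .
\end{align*}
Summing over $B$ gives $S_q(V)=q^2\sum_ae(-(a+\bar a\det V)/q)$. By Weil's bound for Kloosterman sums, $|S_q(V)|\ll q^{11/4}$.

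Let $x=q/L\ll1$. After multiplication by a fixed cutoff in $y$, we can write $h(x,y)=\int p(t)e(ty)\,dt$, and the bounds on the derivatives of $h$ give $|p(t)|\ll(1+x|t|)^{-5}$. The integral $\int w(X)e(t\det X+\xi\cdot X)\,dX$ is always $O((1+|t|)^{-2})$, since $\det$ is a non-degenerate quadratic form in four variables. By integration by parts, it is $O(|\xi|^{-7})$ when $|\xi|\ge C|t|$ and $|\xi|\ge1$. Integrating in $t$, we obtain
$$
|I_q(\xi)|\ll|\xi|^{-1}(1+x|\xi|)^{-5}\qquad(|\xi|\ge1).
$$
The first of the two bounds, applied to $Xw(X)$, also gives $|\nabla I_q|\ll1$. Since $I_q(0)=0$ by the hypothesis on $w$, we have $|I_q(\xi)|\ll|\xi|$.

The points $\xi=L(\Theta-V/q)$ form a translate of $x^{-1}\Z^4$. All of them except the one nearest to the origin contribute $O(x)$ in total to $\sum_V|I_q(\xi)|$. The nearest one has maximum norm $L\|q\Theta\|_\Z/q$. It contributes $O(1/H)$ if $q\le H$, and $O(1)$ otherwise. The sum is therefore at most a constant times
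$$
L^2\Big(\sum_{q\ll L}q^{-5/4}\,\frac qL+\frac1H+\sum_{q>H}q^{-5/4}\Big)\ll L^2H^{-1/4}.\qedhere
$$
\end{proof}

From now on $Z$ is the marked set of Theorem~\ref{thm:incr}, and constants may depend on it. Let $\mathbf z=(z^1,\dots,z^d)\in\R^{2d}$. For $K\ge2$ put $H=K^{4(20d+29)}$. We say that $T$ is \emph{$K$-regular} if $T\ge H^2$ and there is no $n\in\Z^{2d}$ with
$$
|n|_\infty\le H^2,\qquad H^{-3}\le T\,\|n\cdot\mathbf z\|_\Z\le H^3 .
$$

\begin{lemma}\label{lem:reg}
Only $O(\log K)$ powers of two fail to be $K$-regular.
\end{lemma}

\begin{proof}
Consider any $2d+2$ non-zero values $t_1>\dots>t_{2d+2}$ of $\|n\cdot\mathbf z\|_\Z$ with $|n|_\infty\le H^2$. We have $t_i=n_i\cdot(\mathbf z,1)$ for vectors $n_i\in\Z^{2d+1}$ of size $O(H^2)$. By Cramer's rule these vectors satisfy a non-trivial linear relation with integer coefficients of size $O(H^{4d+2})$. If $i$ is the first index with a non-zero coefficient, then $i<2d+2$ and $t_i\ll H^{4d+2}t_{i+1}$. It follows that all the non-zero values lie in at most $2d+1$ intervals of the form $[H^{-C}t,t]$. Each such interval excludes $O(\log H)$ powers of two, and so does the condition $T\ge H^2$.
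\end{proof}

\section{Renormalization on Farey arcs}\label{sec:ren}

We now have all the ingredients for Theorem~\ref{thm:incr}.

\begin{proof}[Proof of Theorem~\ref{thm:incr}]
Let $\kappa=c_1/50$. We shall prove that, if $T$ and $K$ are powers of two and $T$ is $K$-regular, then there is a partition for which
\begin{equation}\label{eq:goal}
\epsilon_T\ll K^{-\kappa/2}.
\end{equation}
This is enough. Indeed, for each $T$ we use the largest such $K$, or the trivial bound $\epsilon_T\le2$ if there is none. By Lemma~\ref{lem:reg} the latter happens finitely many times. If the largest value is $K$, then $T$ is not $2K$-regular, and this happens $O(\log K)$ times. Hence $\sum_T\epsilon_T\ll1+\sum_KK^{-\kappa/2}\log K<\infty$.

In proving \eqref{eq:goal} we may assume that $K$ is large. Let $L=T/K$, and let $R$ be the largest power of two not exceeding $K^\kappa$.

\smallskip
\emph{The partition.} The Farey fractions of order $L$ cut $[0,1]$ into at most $L^2$ arcs $I=(p_2/q_2,p_1/q_1)$, with $p_1q_2-p_2q_1=1$ and $q_1,q_2\le L<q_1+q_2$. To such an arc we attach
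$$
A=\begin{pmatrix}p_1-p_2&p_2\\q_1-q_2&q_2\end{pmatrix}\in\SL(2,\Z).
$$
Its second row $r$ satisfies $L/3\le|r|\le2L$. We denote the direction of the second row of a matrix $A$ by $\vartheta(A)$. The arc is parametrized by $u\in(0,1)$ through
$$
A(u,1)=q(u)\,(\alpha,1),\qquad q(u)=uq_1+(1-u)q_2,\qquad d\alpha=q(u)^{-2}du .
$$

We discard the arcs with $\min(q_1,q_2)<L/R$. Their total length is $O(1/R)$, since each fraction of denominator $q<L/R$ bounds at most two arcs, of length at most $2/(qL)$.

We also discard the remaining arcs for which $A^{-1}Z$ is not $1/R$-separated. For such an arc there is a non-zero $w\in Z-Z$ with $|w_2|\le2L/R$ and $|w_1-\alpha w_2|\le2/L$ for all $\alpha\in I$. As $L$ is large, $w_2\ne0$, hence $|w_2|\gg1$. There are $O(L/R)$ values of $w_2$, each occurs for $O(|w_2|)$ relevant vectors $w$, and each vector accounts for a length of at most $4/(L|w_2|)$. So the total length is again $O(1/R)$.

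The retained arcs have length at most $R^2/L^2\le T^{-3/2}$. We let $\mathcal I_T$ consist of these arcs and of a fine subdivision of the discarded ones, which contribute $O(1/R)$ to $\epsilon_T$.

\smallskip
\emph{Blocks.} Fix a retained arc. Let $W$ now denote the operators associated with the pull-back of $E$ by $A$, which is an admissible bundle for $A^{-1}Z$. The line $A\lambda_{x,u}$ has direction $(\alpha,1)$. Let $a_m=a_m(x,u)$ be the value of $f$ at its point of height $m$, transported along the line to $A(x,0)$. The integers $h_n=r\cdot k_n(x,u)$ satisfy
$$
h_0=0,\qquad h_{n+1}-h_n\in\{q_1,q_2\},\qquad|h_n-nq(u)|\le L .
$$
Define $F_\tau(x,u)=\sum_{0\le m<h_1}e(-m\tau)a_m$. Translating $\lambda_{x,u}$ by $-k_n$ lowers the heights on $A\lambda_{x,u}$ by $h_n$. Therefore
\begin{equation}\label{eq:block}
W^n_{u,\tau r}F_\tau=\sum_{h_n\le m<h_{n+1}}e(-m\tau)a_m .
\end{equation}

Cut $(0,1)$ into $R^2$ equal intervals $J$, and let $q_J$ be a value of $q$ on $J$. Let $N$ be a multiple of $K/R$ nearest to $T/q_J$. Then $N\in[K,KR]$ belongs to a fixed set of at most $R^2$ values. On $J$ we have $q(u)=q_J(1+O(1/R))$ and $Nq(u)=T(1+O(1/R))$. We claim that, for irrational $u\in J$,
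\begin{equation}\label{eq:compare}
\int_0^1\Big|\rho_{\alpha,T}(\tau)-\frac1T\Big\|\sum_{0\le n<N}W^n_{u,\tau r}F_\tau(\cdot,u)\Big\|^2\Big|\,d\tau\ll R^{-1/2}.
\end{equation}

Fix a line $\lambda_{x,u}$ missing $A^{-1}Z$. For an interval $\Delta$ of integers put
$$
G_\Delta(\tau)=\frac1T\Big|\sum_{m\in\Delta}e(-m\tau)a_m\Big|^2 .
$$
If $\Delta$ and $\Delta'$ have length $O(T)$ and differ in $O(T/R)$ elements, then $\|G_\Delta-G_{\Delta'}\|_{L^1}\ll R^{-1/2}$, by Parseval's identity and the Cauchy--Schwarz inequality. For real $t\ge0$ let $m=\lfloor tq(u)\rfloor$ and $n=\lfloor t\rfloor$. The intervals $[m,m+T)$ and $[h_n,h_{n+N})$ differ in $O(L+T/R)=O(T/R)$ elements. By the equidistribution of the rotation by $\alpha$, the mean value of $G_{[m,m+T)}$ over $t\geq0$ is $\rho_{\alpha,T}$. By \eqref{eq:block} and the equidistribution of the rotation by $u$, the mean value of $G_{[h_n,h_{n+N})}$ is the second term in \eqref{eq:compare}. The claim follows.

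The same estimate holds for $2T$ and $2N$. We subtract the two, expand the squares and integrate over $u\in J$, replacing the Jacobian $q(u)^{-2}$ by $q_J^{-2}$. Since $q_J^{-2}N/T\le R^3L^{-3}$, we obtain
\begin{equation}\label{eq:Q}
\epsilon_T\ll R^{-1/2}+R^3L^{-3}\sum_{I,J}\int_0^1|Q_{I,J}(\tau)|\,d\tau,
\end{equation}
where $I$ ranges over the retained arcs and
$$
Q_{I,J}(\tau)=\sum_{|n|<2N}\eta_N(n)\int_J\langle W^n_{u,\tau r}F_\tau,F_\tau\rangle\,du .
$$

\smallskip
\emph{Reduction to finitely many polynomials.} Let $\delta=K^{-10}$. Let $Z'$ be any marked set whose points have coordinates in $\delta\Z$ and lie within $\delta$ of the corresponding points of $A^{-1}Z$. It is $1/(2R)$-separated. Outside the squares of radius $\delta$ centered at $Z'$, our bundle coincides with an admissible bundle $E'$ for $Z'$. Let $\Psi_i$ and $P_{ij}$ be the sections and polynomials of \S\ref{sec:seg} for the data $Z',E',J,N$.

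From each cell of $Z'$ remove the points with $|x+uz_2-z_1|\le2\delta$ for some $z\in Z'$ with $|z_2|\le4R$. What remains is convex. For $(x,u)$ in this trimmed cell, the part $|y|\le2R$ of $\lambda_{x,u}$ misses the squares. This part contains the points at which $a_0,\dots,a_{h_1-1}$ are evaluated, because $A(x+uy,y)$ has height $(q_1-q_2)x+q(u)y$ and $q(u)\ge L/R$. As $(x,u)$ varies, the images of these points move horizontally without meeting $Z$, and $f$ is parallel along such motions. Moreover $h_1$ is constant on the cell, since $(1,1)\in Z'$. Hence
$$
F_\tau=\sum_ic_i(\tau)\Psi_i\quad\text{on the trimmed cells,}
$$
where the $c_i$ are trigonometric polynomials of degree less than $L$, with $\int|c_i|^2\le L$. We take $c_i=0$ if the trimmed cell is empty.

Compare $Q_{I,J}$ with
$$
Q'(\tau)=\sum_{i,j}c_i(\tau)\overline{c_j(\tau)}\,P_{ij}(\tau r).
$$
Their integrands in $(x,u)$ agree, unless $|x+uz_2-z_1|\le2\delta$ for some $z\in Z'$ with $|z_2|\le2N+4R$. This exceptional set has measure $O(N\delta)$. On it, each of the $O(N)$ terms has $L^1(d\tau)$ norm $O(L)$. Thus $\|Q_{I,J}-Q'\|_{L^1}\ll N^2\delta L$, and these errors contribute $O(R^7K^2\delta)=O(1/K)$ to \eqref{eq:Q}.

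Let $g_{ij}$ be the majorant of Lemma~\ref{lem:Kak} for $P_{ij}$. Cut the circle into $L$ equal arcs $\Delta$. As $\tau$ runs over $\Delta$, the point $\tau r$ describes a segment of direction $\vartheta(A)$ and of length at most $2$. By \eqref{eq:sieve},
$$
\int_0^1|Q'|\le\sum_{i,j}\sum_\Delta\sup_\Delta|c_ic_j|\cdot\frac{g_{ij}(\vartheta(A))}{|r|}\ll L\sum_{i,j}g_{ij}(\vartheta(A)).
$$
The polynomials $c_i$, over which we have no further control, have now disappeared.

Let $g_{Z'}$ be the sum of the functions $g_{ij}$ over all choices of $E',J,N,i,j$. It has $O(R^{12})$ terms and depends only on $Z'$ and $K$. Since $N\ge K\ge R^{1/c_1}$, Lemmas~\ref{lem:L2} and~\ref{lem:Kak} bound its mean $\bar g_{Z'}$ and its derivatives:
\begin{equation}\label{eq:g}
\bar g_{Z'}\ll R^{12}K^{-c_1/3},\qquad\|g_{Z'}\|_{C^7}\ll K^{28}.
\end{equation}
For grid configurations which are not $1/(2R)$-separated marked sets, we put $g_{Z'}=0$.

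\smallskip
\emph{Summation over the arcs.} Let $\{\psi_{Z'}\}$ be a smooth partition of unity on $(\T^2)^d$, made of the translates by the $K^{20d}$ grid points of one non-negative bump function rescaled to radius $\delta$. Fix a smooth compactly supported function $w\ge0$ of a matrix $X$, which depends only on the lengths of its rows $X_1,X_2$. We require that $w=0$ for $|X_2|\le1/4$, and that $w\ge1$ for $|X_1|\le2$ and $1/3\le|X_2|\le2$. The previous step applies to every $Z'$ with $\psi_{Z'}(A^{-1}\mathbf z)\ne0$, hence
$$
\epsilon_T\ll R^{-1/2}+\frac{R^3}{L^2}\sum_{Z'}\ \sum_{A\in\SL(2,\Z)}w(A/L)\,\psi_{Z'}(A^{-1}\mathbf z)\,g_{Z'}(\vartheta(A)).
$$
We have $\sum_Aw(A/L)\ll L^2$, since each second row has $O(1)$ completions in the support. By \eqref{eq:g}, the means $\bar g_{Z'}$ therefore contribute $O(R^{15}K^{-c_1/3})$, which is $O(R^{-1/2})$ by the choice of $\kappa$.

It remains to treat the weights
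$$
w_{Z'}(X)=w(X)\big(g_{Z'}(\vartheta(X))-\bar g_{Z'}\big),
$$
whose $C^7$ norm is $O(K^{28})$. Right multiplication by a rotation preserves $w$, $\det X$ and $dX$, and it rotates $\vartheta(X)$. Hence $w_{Z'}$ satisfies the hypothesis of Lemma~\ref{lem:exp}.

Expand $\psi_{Z'}$ in a Fourier series. The sum of the moduli of its coefficients is $O(1)$, and the frequencies of size greater than $K^{11}$ contribute $O_a(K^{-a})$ for every $a$. Since $A^{-1}$ depends linearly on $A$, each of the other characters, evaluated at $A^{-1}\mathbf z$, has the form $e(\Theta\cdot A)$. The entries of $\Theta$ are of the form $n\cdot\mathbf z$, with $n\in\Z^{2d}$ and $|n|_\infty\le K^{11}\le H$. Because $T$ is $K$-regular, we have $H\le L$ and, for every $q\le H$,
$$
\|q\Theta\|_\Z<\frac1{H^3T}\le\frac1{HL}\qquad\text{or}\qquad\|q\Theta\|_\Z>\frac{H^3}T\ge\frac{H^2}L .
$$
By Lemma~\ref{lem:exp}, the total contribution of the weights $w_{Z'}$ is
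$$
\ll R^3K^{20d}K^{28}H^{-1/4}=R^3/K\le R^{-1/2}.
$$
We conclude that $\epsilon_T\ll R^{-1/2}$, which is \eqref{eq:goal}.
\end{proof}

\end{document}
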